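\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator*{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Multiplicative actions along quadratic forms]{Uniformity estimates for multiplicative actions along quadratic forms and applications}
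\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that suitably averaged correlations of an arbitrary measure preserving action of $(\Q^{>0},\times)$ along pairwise coprime nondegenerate binary quadratic forms are controlled by the Gowers norms of a function attached to a reducible form. The other forms may be irreducible, and there may be any number of them. This covers the correlations that count solutions of $x^2+by^2=z^2$, for every $b$. The proof rests on a zero entropy theorem for actions of the affine group. As an application, we obtain sets of multiplicative recurrence from rational functions with arbitrarily many irreducible quadratic factors. In particular, every set of positive multiplicative density contains two edges of an Euler brick.
\end{abstract}

\maketitle

\section{Introduction and results}

For $a,b,c\in\N$, Rado's theorem says that $ax+by=cz$ has a monochromatic solution in every finite coloring of $\N$ exactly when $c\in\{a,b,a+b\}$. The same criterion is expected to govern $ax^2+by^2=cz^2$ (see \cite{FKM2}). The case $a=b=c$ is the question of Erd\H{o}s and Graham on Pythagorean triples, settled for two colors in \cite{HKM} and again in \cite{Leng}. The cases $c=a$ and $c=b$ amount to the following.

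\begin{conjecture}\label{conj}
For every $b\in\Q^{>0}$, each finite coloring of $\N$ admits a monochromatic solution of $x^2+by^2=z^2$.
\end{conjecture}

The solutions are proportional to $(t^2-b,\,2t,\,t^2+b)$ with $t\in\Q$. One is therefore led to a \emph{multiplicative system}, that is, a measure preserving action $T$ of $(\Q^{>0},\times)$ on a probability space $(X,\mu)$, and to additive averages in $t$ of
\begin{equation}\label{eq:triple}
\int T_{2t}f_0\cdot T_{t^2-b}f_1\cdot T_{t^2+b}f_2\,d\mu .
\end{equation}
This approach originates with Frantzikinakis and Host \cite{FH}. Donoso, Le, Moreira and Sun \cite{DLMS} proposed to study such averages in general, and asked which algebraic sets are sets of multiplicative recurrence.

When only two functions are present, the spectral theorem reduces the problem to one about multiplicative functions. In this way Frantzikinakis, Klurman and Moreira \cite{FKM1,FKM2} proved partition regularity for Pythagorean pairs, and for the pairs $(x,y)$ and $(y,z)$ in Conjecture~\ref{conj}. Their method meets two obstacles. There is no spectral theorem for three or more functions, and the Daboussi--K\'atai criterion removes only one irreducible quadratic form, while \eqref{eq:triple} usually has two. Later work on three or more functions has concentrated on special systems: finitely generated ones \cite{Fra}, pretentious ones \cite{FM}, and those given by finitely many multiplicative functions \cite{AM}.

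In this paper we use entropy to get past both obstacles. We do not prove Conjecture~\ref{conj}. We prove the uniformity half of a circle method for it, for every system and for any number of forms. What is still missing is described in Section~\ref{sec:open}.

\subsection{Uniformity estimates}

Call $f\in L^\infty(\mu)$ \emph{uniform} if, for every $s\geq 2$,
\[
\lim_{N\to\infty}\int\big\|\big(f(T_nx)\big)_{n\leq N}\big\|_{U^s[N]}\,d\mu(x)=0,
\]
where $U^s[N]$ is the Gowers norm. By the inverse theorem \cite{GTZ}, this says that the sequences $n\mapsto f(T_nx)$ do not correlate with nilsequences.

We average with explicit means $\m_1,\m_2,\dots$ on $\Q$, which depend neither on the system nor on the forms. Under $\m_1$, the variable $t$ is a ratio of two large integers, shifted and then divided by a highly divisible integer, much as in \cite{FKM1}. Under $\m_k$, it is a continued fraction whose $k$ entries are chosen according to $\m_1$. The definitions are in Section~\ref{sec:means}. We put $T_{-r}=T_r$.

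\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_d\in\Q[t]$ be quadratic polynomials such that $tP_1\cdots P_d$ has no repeated root. Let $(X,\mu,T)$ be a multiplicative system, and let $f_0,\dots,f_d$ be measurable functions bounded by $1$. If $f_0$ is uniform, then
\[
\sum_{k=1}^\infty\Big|\E_{t\sim\m_k}\int T_tf_0\cdot T_{P_1(t)}f_1\cdots T_{P_d(t)}f_d\,d\mu\Big|^2\leq d^2 .
\]
In particular, the averages tend to $0$ as $k\to\infty$.
\end{theorem}

Any family of pairwise coprime nondegenerate binary quadratic forms with a reducible member takes this shape after a linear change of variables. Theorem~\ref{thm:main} is a case of Theorem~\ref{thm:general}, which also allows several commuting actions and certain forms of other degrees. For \eqref{eq:triple} it gives the following.

\begin{corollary}
Let $b\in\Q\setminus\{0\}$, let $(X,\mu,T)$ be a multiplicative system, and let $A,B,C\subset X$ be measurable. If $1_A-\mu(A)$ is uniform, then
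\[
\lim_{k\to\infty}\E_{t\sim\m_k}\Big(\mu\big(T_{2t}^{-1}A\cap T_{t^2-b}^{-1}B\cap T_{t^2+b}^{-1}C\big)-\mu(A)\,\mu\big(T_{t^2-b}^{-1}B\cap T_{t^2+b}^{-1}C\big)\Big)=0 .
\]
\end{corollary}

Uniformity cannot be replaced by a mixing assumption on $T$. Following an example of Frantzikinakis recorded in \cite{DLMS}, let $X$ be the dual group of $(\Q,+)$ and $T_rx=r^2x$. This action is mixing, and yet \eqref{eq:triple} equals $1$ for the characters $f_0,f_1,f_2$ with frequencies $b,1,-1$.

\subsection{Entropy of affine actions}

Theorem~\ref{thm:main} is derived from a statement in which no arithmetic appears.

\begin{theorem}\label{thm:entropy-intro}
Let the affine group of $\Q$ act on a probability space by measure preserving maps, and let $S_{r,u}$ be the operator representing $y\mapsto ry+u$. Let $r_j,u_j\in\Q(s)$ be such that $1,r_1,u_1,\dots,r_d,u_d$ are linearly independent over $\Q$. Let $\phi_1,\dots,\phi_d$ be bounded, and let $\n$ be a mean on $\Q$ that vanishes on finite sets. Then the weak average
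\[
\E_{s\sim\n}\ \prod_{j=1}^d S_{r_j(s),u_j(s)}\phi_j
\]
has zero entropy for the subgroup of translations.
\end{theorem}

This is a case of Theorem~\ref{thm:entropy}. Its starting point is the principle of Katz and Trevisan \cite{KT} that a locally decodable code carries little information. The telescoping of entropies in the proof is in the spirit of Tao's entropy decrement argument \cite{Tao}, although it runs over a chain of subgroups and not over scales.

\subsection{Sets of multiplicative recurrence}

Theorem~\ref{thm:general} has new consequences even for single recurrence.

\begin{theorem}\label{thm:rec}
Let $R\in\Q(t)$. Suppose that all its zeros and poles on the projective line have degree at most $2$ over $\Q$, and that at least two of them are rational and simple. Then for every multiplicative system, every measurable set $A$ and every $\varepsilon>0$, there are infinitely many $t\in\Q$ with
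\[
\mu\big(A\cap T_{R(t)}^{-1}A\big)>\mu(A)^2-\varepsilon .
\]
In particular, the nonzero values of $|R|$ form a set of multiplicative recurrence.
\end{theorem}

The cases $R=2t/(t^2+b)$ are due to Frantzikinakis, Klurman and Moreira \cite{FKM1,FKM2}, and $b=-1$ gives \cite[Conjecture 1.2]{DLMS}. Theorem~\ref{thm:rec} places no limit on the number of irreducible factors. This allows us to treat the three-dimensional version of the problem of Pythagorean pairs. An \emph{Euler brick} is a triple $x,y,z\in\N$ for which $x^2+y^2$, $x^2+z^2$ and $y^2+z^2$ are all squares.

\begin{corollary}\label{cor:brick}
Every subset of $\N$ of positive upper multiplicative density contains two edges of an Euler brick. Hence, in every finite coloring of $\N$, some Euler brick has two edges of the same color.
\end{corollary}

Both statements are proved in Section~\ref{sec:rec}.

\subsection*{Organization of the paper}
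Section~\ref{sec:background} defines the means and collects what we need about linear patterns and entropy. The zero entropy theorem is proved in Section~\ref{sec:entropy}, and the uniformity estimate in Section~\ref{sec:forms}. Section~\ref{sec:rec} contains the applications, and Section~\ref{sec:open} lists some questions.

\section{Background}\label{sec:background}

\subsection*{Notations}
We write $[N]=\{1,\dots,N\}$ and $T_rf=f\circ T_r$. The letter $p$ denotes a prime, and $v_p$ is the $p$-adic valuation. The degree of a rational function is the degree of its numerator minus that of its denominator. The group $GL_2(\Q)$ acts on $\Q\cup\{\infty\}$ by M\"obius maps, and
\[
g_s=\begin{pmatrix}s&1\\1&0\end{pmatrix},\qquad\text{so that}\quad g_st=s+\frac1t\quad\text{and}\quad g_s\infty=s .
\]

\subsection{Means on the rationals}\label{sec:means}

A \emph{mean} $\n$ on $\Q$ is a positive linear functional $a\mapsto\E_{t\sim\n}a(t)$ on bounded functions that sends $1$ to $1$. It is \emph{diffuse} if it vanishes on finite sets. A diffuse mean can be applied to a function that is undefined at finitely many points. Iterated means need not commute, and we never exchange their order.

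Fix a free ultrafilter on $\N$, and write $\Lim$ for the limit along it. Let
\[
\mathcal Q_K=\Big\{\pm\prod_{p\leq K}p^{a_p}: K<a_p\leq 2K\Big\},\qquad L_K=K\max\mathcal Q_K ,
\]
and define
\begin{align*}
\E_{t\sim\m_1}a(t)&=\Lim_{K}\ \E_{Q\in\mathcal Q_K}\ \E_{u\in[L_K]}\ \Lim_{N}\ \E_{m,n\in[N]}a\Big(\frac{m/n+u}{Q}\Big),\\
\E_{t\sim\m_{k+1}}a(t)&=\E_{s\sim\m_1}\ \E_{t\sim\m_k}a(g_st).
\end{align*}

\begin{lemma}\label{lem:means}
Each $\m_k$ is diffuse and invariant under $t\mapsto rt+h$, for all $r\in\Q^\times$ and $h\in\Q$.
\end{lemma}

\begin{proof}
Diffuseness is clear. For $\m_1$, dilation by $r$ replaces $Q$ by $Q/r$, and $(\mathcal Q_K)$ is a F\o lner sequence in $\Q^\times$. Translation by $h$ replaces $u$ by $u+hQ$, and for large $K$ the number $hQ$ is an integer of size at most $|h|L_K/K$. The general case follows by induction, because $r(s+1/t)+h=(rs+h)+1/(t/r)$.
\end{proof}

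\subsection{Linear patterns}

We use the generalized von Neumann theorem for bounded functions \cite[Proposition 7.1]{GT}. Let $L_0,\dots,L_l$ be pairwise non-proportional integer linear forms in two variables. Then there are $s,C\in\N$ and a function $\kappa$, with $\kappa(\delta)\to0$ as $\delta\to0$, such that
\begin{equation}\label{eq:gvn}
\Big|\E_{m,n\in[N]}\prod_{i=0}^l a_i\big(|L_i(m,n)|\big)\Big|\leq\kappa\big(\|a_0\|_{U^s[CN]}\big)+o_{N\to\infty}(1)
\end{equation}
uniformly over sequences $a_i$ bounded by $1$. The absolute values are handled by cutting $[N]^2$ into convex regions on which the forms have constant signs.

\begin{lemma}\label{lem:linear}
Let $f$ be uniform, let $F_1,\dots,F_l\in L^\infty(\mu)$, and let $u_1,\dots,u_l$ be distinct nonzero rationals. Then, for every $k$,
\[
\E_{t\sim\m_k}\int T_tf\cdot\prod_{i=1}^lT_{t+u_i}F_i\,d\mu=0 .
\]
\end{lemma}

\begin{proof}
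Freeze every variable in the definition of $\m_k$ except the innermost pair $(m,n)$. Then $t=L(m,n)/L'(m,n)$ for two independent rational linear forms. Put $u_0=0$, and choose $c\in\N$ so that the forms $L_i=c(L+u_iL')$ are integral. They are pairwise non-proportional. Composing with $T_{cL'(m,n)}$ turns the integral into $\int T_{L_0(m,n)}f\prod_i T_{L_i(m,n)}F_i\,d\mu$. Applying \eqref{eq:gvn} at each point of $X$ shows that the innermost limit is $0$.
\end{proof}

\subsection{Entropy}

Let $H$ denote Shannon entropy. Suppose that a countable abelian group $G$ acts on a probability space, with associated operators $U_g$. For a random variable $\zeta$ with finitely many values, put
\[
h_G(\zeta)=\inf_F\frac1{|F|}H(U_g\zeta:g\in F),
\]
where $F$ runs over the nonempty finite subsets of $G$. The infimum equals the limit along any F\o lner sequence \cite{DFR}. Consequently $h_G$ inherits monotonicity and submodularity from $H$, and
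\begin{equation}\label{eq:rokhlin}
h_G(\xi,\zeta)\leq h_G(\xi)+H(\zeta\mid U_g\xi:g\in G).
\end{equation}
The sets $E$ with $h_G(1_E)=0$ form a $\sigma$-algebra, the \emph{Pinsker algebra}; see \cite[Chapter 9]{KL}. When $G=(\Q,+)$ we denote it by $\Pi$.

\begin{lemma}\label{lem:pinsker}
Let $(\Q,+)$ act on a probability space and let $|Z|\leq1$. If $\E(Z\mid U_uZ:u\in F)=0$ for every finite $F\subset\Q\setminus\{0\}$, then $\E(Z\mid\Pi)=0$.
\end{lemma}

\begin{proof}
Let $E\in\Pi$ and $\lambda>0$. Choose a finite set $F$ such that $Y=(U_u1_E)_{u\in F}$ has entropy at most $\lambda^2|F|$, and let $\pi$ be the law of $Y$. For $y\in\{0,1\}^F$ put $S_y=\operatorname{Re}\sum_{u\in F}y_uU_uZ$. The variables $U_uZ$ are martingale differences in any order, so Hoeffding's lemma gives $\E e^{\lambda S_y}\leq e^{\lambda^2|F|/2}$. By Jensen's inequality,
\[
\lambda\E S_Y-H(Y)=\E\log\big(\pi(Y)e^{\lambda S_Y}\big)\leq\log\sum_y\pi(y)\E e^{\lambda S_y}\leq\frac{\lambda^2|F|}2 .
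\]
Since $\E S_Y=|F|\operatorname{Re}\E(1_EZ)$, we get $\operatorname{Re}\E(1_EZ)\leq 3\lambda/2$. Letting $\lambda\to0$, and repeating the argument for unimodular multiples of $Z$, we find $\E(1_EZ)=0$.
\end{proof}

\section{A zero entropy theorem for affine actions}\label{sec:entropy}

Let $\mathcal A$ be an abelian group with a homomorphism $\rho\colon\mathcal A\to\Q^\times$. Let $\Q\rtimes\mathcal A$ act on a probability space by measure preserving maps. We write $U_u$ (for $u\in\Q$) and $A$ (for $A\in\mathcal A$) for the operators on random variables, so that
\begin{equation}\label{eq:comm}
AU_u=U_{\rho(A)u}A .
\end{equation}
By \eqref{eq:comm} we have $h_\Q(A\zeta)=h_\Q(\zeta)$, and so the whole group preserves $\Pi$.

\begin{theorem}\label{thm:entropy}
Let $r_j,u_j\in\Q(s)$ be such that $1,r_1,u_1,\dots,r_d,u_d$ are linearly independent over $\Q$. For all but finitely many $s\in\Q$, let $A_j(s)\in\mathcal A$ satisfy $\rho(A_j(s))=r_j(s)$. Let $\phi_1,\dots,\phi_d$ be bounded by $1$, and put
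\[
\Psi_s=\prod_{j=1}^dU_{u_j(s)}A_j(s)\phi_j .
\]
Then, for every diffuse mean $\n$, the weak $L^2$ average $\Psi=\E_{s\sim\n}\Psi_s$ is $\Pi$-measurable.
\end{theorem}

The idea is that $\Psi$ can be decoded from translates of the $\phi_j$ in many ways. We shall build one random variable $\Xi$ that decodes a very large number of dilates of $\Psi$, each from two different positions. Every such coincidence costs $\Xi$ a fixed amount of entropy.

\subsection{Shared information lowers entropy}

\begin{lemma}\label{lem:decrement}
Let $G=G_0\oplus\Z e_1\oplus\dots\oplus\Z e_M$ be a free abelian group of finite rank. Let $(\Xi(g),\zeta_1(g),\dots,\zeta_M(g))_{g\in G}$ be a stationary process with finitely many values. Suppose that for each $\ell\in[M]$ we have $h_G(\zeta_\ell(0))\geq h$ and
\[
H\big(\zeta_\ell(0)\mid\Xi(g):g\in G_0\big)\leq\varepsilon,\qquad
H\big(\zeta_\ell(0)\mid\Xi(g):g\in G_0+e_\ell\big)\leq\varepsilon .
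\]
Then $M(h-2\varepsilon)\leq H(\Xi(0))$.
\end{lemma}

\begin{proof}
Write $h_\ell$ for the entropy with respect to $G_0+\Z e_1+\dots+\Z e_\ell$. Fix $\ell$, and put $Y=\Xi(0)$, $Y'=\Xi(e_\ell)$ and $Z=\zeta_\ell(0)$. We have
\[
h_\ell(Y)=\lim_{n\to\infty}\frac1n\,h_{\ell-1}\big(\Xi(0),\Xi(e_\ell),\dots,\Xi(ne_\ell)\big).
\]
By submodularity and stationarity, the increments in $n$ of the entropy on the right are non-increasing. Hence $h_\ell(Y)\leq h_{\ell-1}(Y,Y')-h_{\ell-1}(Y)$. Submodularity and \eqref{eq:rokhlin} give
\[
h_{\ell-1}(Y,Y')\leq h_{\ell-1}(Y,Z)+h_{\ell-1}(Y',Z)-h_{\ell-1}(Z)\leq2h_{\ell-1}(Y)+2\varepsilon-h ,
\]
where we used $h_{\ell-1}(Z)\geq h_G(Z)$. Thus $h_\ell(Y)\leq h_{\ell-1}(Y)-(h-2\varepsilon)$. Now sum over $\ell$, using $h_M(Y)\geq0$ and $h_0(Y)\leq H(Y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

Let $\zeta$ be the indicator of a set in the $\sigma$-algebra generated by $\Psi$, and let $h=h_\Q(\zeta)$. We must show that $h=0$. Fix $\varepsilon>0$.

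\smallskip
\emph{Step 1: decoding.} There is $\eta>0$ such that $H(\zeta\mid\Psi')\leq\varepsilon$ whenever $\|\Psi'-\Psi\|_2\leq\eta$. To see this, approximate $\zeta$ in $L^1$ by a Lipschitz function of $\Psi$ and use Fano's inequality. Fix an integer $J\geq32/\eta^2$. When the square below is expanded, the cross terms vanish by the definition of $\Psi$, so
\[
\E_{s_1\sim\n}\cdots\E_{s_J\sim\n}\Big\|\frac1J\sum_{i=1}^J\Psi_{s_i}-\Psi\Big\|_2^2\leq\frac4J .
\]
Let $\mathcal T\subset\Q^J$ be the set of tuples for which this norm is defined and is at most $\eta/2$. The iterated mean of $\mathcal T$ is at least $1/2$. The zero set of a nonzero polynomial has iterated mean $0$, by induction on $J$, because $\n$ is diffuse. So $\mathcal T$ is Zariski dense.

Let $\xi$ be obtained by rounding each coordinate of $(\phi_1,\dots,\phi_d)$ to a finite $\eta/(2d)$-net of the unit disc. Rounding changes each $\Psi_s$ by at most $\eta/2$. Therefore
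\begin{equation}\label{eq:decode}
H\big(\zeta\mid U_{u_j(s_i)}A_j(s_i)\xi: i\in[J],\ j\in[d]\big)\leq\varepsilon\qquad\text{for all }(s_1,\dots,s_J)\in\mathcal T .
\end{equation}

\smallskip
\emph{Step 2: a cube of words.} Let $K\in\N$. Consider the alphabet $\Sigma=\Sigma_+\cup\Sigma_-$, where $\Sigma_\pm=\{\pm\}\times[J]\times[d]$. Take parameters $\mathbf s=(s_{k,\pm,i})\in\mathcal T^{2K}$, with one tuple from $\mathcal T$ for each position $k\in[K]$ and each sign. For a letter $\sigma=(\pm,i,j)$, let $A_{k,\sigma}$, $r_{k,\sigma}$ and $u_{k,\sigma}$ be the values of $A_j$, $r_j$ and $u_j$ at $s_{k,\pm,i}$.

A \emph{line} is a word of length $K$ over $\Sigma$ in which one position has been left blank. There are $M=K|\Sigma|^{K-1}$ lines. Filling the blank of a line $\ell$ with a letter $\sigma$ gives a word $\ell[\sigma]\in\Sigma^K$. For a word $w$, and for a line $\ell$ whose blank is at position $k$, define
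\[
\xi_w=\prod_{k'=1}^KA_{k',w_{k'}}\,\xi,\qquad
\zeta_\ell=\prod_{k'\neq k}A_{k',\ell_{k'}}\,\zeta,\qquad
c_{\ell,\sigma}=u_{k,\sigma}\prod_{k'\neq k}r_{k',\ell_{k'}} ,
\]
where the first two products are compositions of operators. Apply $\prod_{k'\neq k}A_{k',\ell_{k'}}$ to \eqref{eq:decode}. By \eqref{eq:comm} and the commutativity of $\mathcal A$, we obtain for each of the two signs
\begin{equation}\label{eq:decode2}
H\big(\zeta_\ell\mid U_{c_{\ell,\sigma}}\xi_{\ell[\sigma]}:\sigma\in\Sigma_\pm\big)\leq\varepsilon .
\end{equation}

\smallskip
\emph{Step 3: the shifts are independent.} Regard the entries of $\mathbf s$ as indeterminates. For fixed $k$, the $2|\Sigma|$ functions $r_{k,\sigma},u_{k,\sigma}$ are linearly independent over $\Q$. Indeed, in a linear relation the terms involving any one variable must add up to a constant, and then their coefficients vanish by hypothesis. Different positions involve disjoint sets of variables, and the $c_{\ell,\sigma}$ are distinct products with one factor from each position. Hence the $c_{\ell,\sigma}$ are linearly independent rational functions of $\mathbf s$.

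Let $G$ be the free abelian group with basis $(e_{\ell,\sigma})$. Each $\mathbf s\in\mathcal T^{2K}$ gives a homomorphism $c\colon G\to\Q$ with $c(e_{\ell,\sigma})=c_{\ell,\sigma}$, and so a stationary process
\[
\Xi(g)=\big(U_{c(g)}\xi_w\big)_{w\in\Sigma^K},\qquad\zeta_\ell(g)=U_{c(g)}\zeta_\ell\qquad(g\in G).
\]
Its values lie in a finite set that does not depend on $\mathbf s$. Since $\mathcal T^{2K}$ is Zariski dense, for any finite $F\subset G$ we can choose $\mathbf s$ so that $c$ is injective on $F$. For such $\mathbf s$,
\[
H\big(\zeta_\ell(g):g\in F\big)\geq|F|\,h_\Q(\zeta_\ell)=|F|\,h .
\]
Let $F$ exhaust $G$, and pass to a weak limit of the laws of these processes. Entropies of finitely many coordinates are continuous in the law. The limit process therefore satisfies $h_G(\zeta_\ell(0))\geq h$ and $H(\Xi(0))\leq|\Sigma|^KH(\xi)$. By \eqref{eq:decode2} it also satisfies, for each sign,
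\[
H\big(\zeta_\ell(0)\mid\Xi(e_{\ell,\sigma}):\sigma\in\Sigma_\pm\big)\leq\varepsilon .
\]

\smallskip
\emph{Step 4: conclusion.} Fix $\sigma^*\in\Sigma_-$ and put $e_\ell=e_{\ell,\sigma^*}$. Let $G_0$ be generated by all $e_{\ell,\sigma}$ with $\sigma\in\Sigma_+$ and all $e_{\ell,\sigma}-e_\ell$ with $\sigma\in\Sigma_-$. Then $G=G_0\oplus\bigoplus_\ell\Z e_\ell$, and Lemma~\ref{lem:decrement} gives
\[
K|\Sigma|^{K-1}(h-2\varepsilon)\leq|\Sigma|^KH(\xi).
\]
Neither $\Sigma$ nor $\xi$ depends on $K$. Letting $K\to\infty$ and then $\varepsilon\to0$, we get $h=0$. \qed

\section{Correlations along quadratic forms}\label{sec:forms}

Fix $q\in\N$ and let $\Gamma=(\Q^\times)^q$. We consider measure preserving actions of $\Gamma$ in which the signs act trivially. For $D\in\Z^q$ we write $t^D=(t^{D_1},\dots,t^{D_q})$.

\begin{theorem}\label{thm:general}
Let $P_1,\dots,P_d\in\Q[t]$ be monic quadratic polynomials such that $tP_1\cdots P_d$ has no repeated root. Let $D,e\in\Z^q$ and put $W_0=t^e$. For $j\in[d]$, let $W_j$ be a $q$-tuple of nonzero rational functions over $\Q$, of degrees $D_1,\dots,D_q$, whose finite zeros and poles are roots of $P_j$.

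Let $T$ be an action of $\Gamma$ on $(X,\mu)$, let $f_0,\dots,f_d$ be bounded by $1$, and suppose that $f_0$ is uniform for the action $r\mapsto T_{r^e}$. Then the numbers
\[
\Lambda_k=\E_{t\sim\m_k}\int\prod_{j=0}^dT_{W_j(t)}f_j\,d\mu
\]
satisfy $\sum_{k\geq1}|\Lambda_k|^2\leq d^2$.
\end{theorem}

Theorem~\ref{thm:main} is the case $q=1$, $D=2$, $e=1$. The data of Theorem~\ref{thm:general} stay fixed in this section, and we put $P_0(t)=t$.

\subsection{Random fields}

Let $\mathcal W=(\Q(t)^\times)^q$. The group $GL_2(\Q)$ acts on $\mathcal W$ on the right by
\[
(W|g)(t)=(\gamma t+\delta)^D\,W(gt),\qquad g=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}.
\]
For $u\in\Q$, $c\in\Gamma$ and $r\in\Q^\times$, put
\[
(U_uW)(t)=W(t+u),\qquad(V_{c,r}W)(t)=c\,W(t/r).
\]
The maps $V_{c,r}$ commute with each other, and $V_{c,r}U_u=U_{ru}V_{c,r}$. So the group $\cG$ generated by all these maps is of the kind considered in Section~\ref{sec:entropy}, with $\rho(V_{c,r})=r$. It contains the map $W\mapsto W|g$ for every upper triangular $g$.

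\begin{definition}
A \emph{field} is a family $\Phi=(\Phi_j(W))_{0\leq j\leq d,\,W\in\mathcal W}$ of random variables bounded by $1$ whose joint law is invariant under $\cG$. Its \emph{correlation} is
\[
\Lambda(\Phi)=\E\prod_{j=0}^d\Phi_j(W_j).
\]
\end{definition}

We realize each field by the coordinates on a countable product of closed discs. The group $\cG$ acts on this space, and hence on random variables, with $U_u\Phi_j(W)=\Phi_j(U_uW)$ and similarly for $V_{c,r}$. Laws on this compact space can be averaged by a mean in the weak$^*$ sense, and $\Lambda$ commutes with such averages. We use three constructions.

\smallskip
\emph{The basic fields.} Let $\Theta^{(k)}$ be the field whose law is the average, over $t\sim\m_k$, of the laws of $\big(f_j(T_{W(t)}x)\big)_{j,W}$ with $x\sim\mu$. This makes sense because any finite set of coordinates is defined for all but finitely many $t$. The law is $\cG$-invariant by Lemma~\ref{lem:means} and the invariance of $\mu$. Clearly $\Lambda(\Theta^{(k)})=\Lambda_k$.

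\smallskip
\emph{Refinement.} Given a field $\Phi$, the law of $(\Phi_j(W|g))_{j,W}$ does not change when $g$ is multiplied on the right by an upper triangular matrix. So it depends only on the point $g\infty$. Let $\cR\Phi$ be the family whose law is the average, over $s\sim\m_1$, of the laws of $(\Phi_j(W|g_s))_{j,W}$.

This is again a field. Invariance under multiplication by $c\in\Gamma$ is clear. If $g$ is upper triangular, then $gg_s\infty=gs$, and $\m_1$ is invariant under $s\mapsto gs$.

Since $g_{s_1}\cdots g_{s_l}\infty=g_{s_1}\cdots g_{s_{l-1}}s_l$, iteration gives
\begin{equation}\label{eq:iterate}
\Lambda(\cR^l\Phi)=\E_{s\sim\m_l}\ \E\prod_{j=0}^d\Phi_j(W_j|g_s)\qquad(l\geq1).
\end{equation}
Also, $(W|g_s)(t)=t^DW(g_st)$, and the common factor $t^D$ can be absorbed into $x$. Hence
\begin{equation}\label{eq:basic}
\cR\Theta^{(k)}=\Theta^{(k+1)} .
\end{equation}

\smallskip
\emph{Projection.} Given $\Phi$, let $\Pi$ be the Pinsker algebra of the translations $U_u$ on its probability space. Let $\cP\Phi$ be obtained by keeping the variables $\Phi_0(W)$ and replacing $\Phi_j(W)$ by $\E(\Phi_j(W)\mid\Pi)$ for all $j\geq1$. This is a field, because $\cG$ preserves $\Pi$.

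\subsection{Projection does not change refined correlations}

The next lemma is the only place where we need $W_j$ to have just two singular points. For $0\leq j\leq d$ put
\[
\beta_j(s)=\frac{P_j'(s)}{2P_j(s)} .
\]

\begin{lemma}\label{lem:orbit}
For each $j$ there is $W_j^\circ\in\mathcal W$ with the following property. Whenever $P_j(s)\neq0$, there is $c\in\Gamma$ such that $V_j(s)=V_{c,1/P_j(s)}$ satisfies
\[
W_j|g_s=U_{\beta_j(s)}V_j(s)W_j^\circ .
\]
For $j\geq1$, the tuple $W_j$ also lies in the $\cG$-orbit of $W_j^\circ$.
\end{lemma}

\begin{proof}
Let $j\geq1$, let $\alpha,\alpha'$ be the roots of $P_j$, and put $\delta=(\alpha-\alpha')/2$. The $i$-th component of $W_j$ is a constant multiple of $(t-\alpha)^a(t-\alpha')^{a'}$, where $a+a'=D_i$, and $a=a'$ if $P_j$ is irreducible. Let the $i$-th component of $W_j^\circ$ be $(t+\delta)^a(t-\delta)^{a'}$, which lies in $\Q(t)$. The $i$-th component of $W_j|g_s$ is a constant multiple of
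\[
\Big(t+\frac1{s-\alpha}\Big)^a\Big(t+\frac1{s-\alpha'}\Big)^{a'}
=\Big(t+\beta_j(s)+\frac{\delta}{P_j(s)}\Big)^a\Big(t+\beta_j(s)-\frac{\delta}{P_j(s)}\Big)^{a'} .
\]
So $W_j|g_s$ is a $\Gamma$-multiple of $W_j^\circ\big(P_j(s)(t+\beta_j(s))\big)$, as required. Likewise, $W_j(t)$ is a $\Gamma$-multiple of $W_j^\circ\big(\frac{\alpha+\alpha'}2-t\big)$.

For $j=0$ we have $W_0|g_s=(st+1)^e\,t^{D-e}$ and $\beta_0(s)=1/(2s)$. Here we may take $W_0^\circ=(t+\frac12)^e(t-\frac12)^{D-e}$.
\end{proof}

\begin{proposition}\label{prop:project}
For every field $\Phi$ and every $l\geq1$, we have $\Lambda(\cR^l\cP\Phi)=\Lambda(\cR^l\Phi)$.
\end{proposition}

\begin{proof}
Put $\phi_j=\Phi_j(W_j^\circ)$. By \eqref{eq:iterate} and Lemma~\ref{lem:orbit},
\begin{equation}\label{eq:affine}
\Lambda(\cR^l\Phi)=\E_{s\sim\m_l}\ \E\prod_{j=0}^dU_{\beta_j(s)}V_j(s)\phi_j .
\end{equation}
We claim that, for arbitrary bounded $\phi_0,\dots,\phi_d$ and any $i\in[d]$, the right side is unchanged when $\phi_i$ is replaced by $\E(\phi_i\mid\Pi)$. Applying this for $i=1,\dots,d$ in turn proves the proposition.

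Apply $V_i(s)^{-1}U_{-\beta_i(s)}$ inside the expectation. By \eqref{eq:comm}, the right side of \eqref{eq:affine} becomes $\E(\phi_i\Psi)$, where
\[
\Psi=\E_{s\sim\m_l}\prod_{j\neq i}U_{u_j(s)}A_j(s)\phi_j,\qquad A_j(s)=V_i(s)^{-1}V_j(s),
\]
and
\[
r_j=\rho(A_j)=\frac{P_i}{P_j},\qquad u_j=P_i\cdot(\beta_j-\beta_i)=\frac12\Big(\frac{P_iP_j'}{P_j}-P_i'\Big).
\]
The claim follows from Theorem~\ref{thm:entropy} once we check its hypothesis of linear independence.

Suppose that $\sum_{j\neq i}(a_jr_j+b_ju_j)$ is constant. Let $j\geq1$ with $j\neq i$, and let $\alpha$ be a root of $P_j$. The residue of the sum at $\alpha$ is
\[
P_i(\alpha)\Big(\frac{a_j}{P_j'(\alpha)}+\frac{b_j}2\Big).
\]
Here $P_i(\alpha)\neq0$, and $P_j'$ takes opposite nonzero values at the two roots. So $a_j=b_j=0$. Only $a_0r_0+b_0u_0$ remains. Its residue at $0$ is $P_i(0)(a_0+b_0/2)$, and the coefficient of $s$ in its polynomial part is $a_0-b_0/2$. Hence $a_0=b_0=0$ as well.
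\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Proposition~\ref{prop:project} says nothing about $l=0$. That is the case we need, since there the translates of $W_0$ form a linear pattern. We bridge the gap by alternating the two operations until projection has almost no effect. Define
\[
\Phi^{(1)}=\Theta^{(1)},\qquad\Phi^{(k+1)}=\cR\cP\Phi^{(k)} .
\]
Proposition~\ref{prop:project} gives $\Lambda(\cR^l\Phi^{(k+1)})=\Lambda(\cR^{l+1}\Phi^{(k)})$ for all $l\geq0$. Together with \eqref{eq:basic}, this yields
\begin{equation}\label{eq:same}
\Lambda(\Phi^{(k)})=\Lambda(\cR^{k-1}\Theta^{(1)})=\Lambda_k .
\end{equation}

The operation $\cP$ leaves the variables of index $0$ alone, so they have the same joint law in $\Phi^{(k)}$ as in $\Theta^{(k)}$. Let $Z=\Phi_0^{(k)}(W_0)$. For continuous functions $F_1,\dots,F_l$ on the disc and distinct nonzero rationals $u_1,\dots,u_l$, Lemma~\ref{lem:linear} gives
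\[
\E\Big(Z\prod_{i=1}^lF_i(U_{u_i}Z)\Big)=\E_{t\sim\m_k}\int T_{t^e}f_0\prod_{i=1}^lT_{(t+u_i)^e}(F_i\circ f_0)\,d\mu=0 .
\]
By Lemma~\ref{lem:pinsker}, $\E(Z\mid\Pi)=0$, where $\Pi$ is the Pinsker algebra of $\Phi^{(k)}$. Consequently
\begin{equation}\label{eq:zero}
\Lambda(\cP\Phi^{(k)})=0 .
\end{equation}

For $j\in[d]$ and a field $\Phi$, put $N_j(\Phi)=\E|\Phi_j(W_j)|^2\in[0,1]$. By Lemma~\ref{lem:orbit}, $W_j|g_s$ lies in the $\cG$-orbit of $W_j$ for all but finitely many $s$. So $N_j(\cR\Phi)=N_j(\Phi)$, and therefore
\[
\big\|\Phi_j^{(k)}(W_j)-\E\big(\Phi_j^{(k)}(W_j)\mid\Pi\big)\big\|_2^2
=N_j(\Phi^{(k)})-N_j(\cP\Phi^{(k)})=N_j(\Phi^{(k)})-N_j(\Phi^{(k+1)}).
\]
Subtract \eqref{eq:zero} from \eqref{eq:same}, changing one factor at a time, and apply the Cauchy--Schwarz inequality. We obtain
\[
|\Lambda_k|^2\leq d\sum_{j=1}^d\big(N_j(\Phi^{(k)})-N_j(\Phi^{(k+1)})\big).
\]
The sum over $k$ telescopes and is at most $d^2$. \qed

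\section{Sets of multiplicative recurrence and applications}\label{sec:rec}

Let $\mathcal M$ be the compact group of homomorphisms $\chi\colon\Q^{>0}\to S^1$, extended by $\chi(-r)=\chi(r)$. An element $\chi$ is \emph{pretentious} if there are a Dirichlet character $\psi$ and a real number $\tau$ with
\[
\sum_p\frac{1-\operatorname{Re}\big(\chi(p)\overline{\psi(p)}p^{-i\tau}\big)}p<\infty,
\]
and \emph{aperiodic} otherwise. Both classes are Borel sets (see \cite{FKM2}). Frantzikinakis and Host \cite{FH} proved that every aperiodic $\chi$ satisfies $\|\chi\|_{U^s[N]}\to0$ as $N\to\infty$, for every $s\geq2$.

\subsection{Pretentious functions}

The following lemma is a version, for our means, of the concentration estimates in \cite{FKM1,FKM2}. It has the same proof by the method of Tur\'an and Kubilius.

\begin{lemma}\label{lem:conc}
Let $P,\tilde P\in\Q[t]$ be monic. Suppose that both are linear, or that both are irreducible quadratics with the same splitting field. If $\sigma$ is a finite measure on the pretentious functions, then for every $k$,
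\[
\E_{t\sim\m_k}\int\big|\chi(P(t))-\chi(\tilde P(t))\big|\,d\sigma(\chi)=0 .
\]
\end{lemma}

\begin{proof}
When $P(s)\neq0$, we have $P(s+1/t)=t^{-\deg P}P(s)P^{(s)}(t)$, where $P^{(s)}$ is monic and has the same degree and splitting field as $P$. By induction on $k$, it is therefore enough to treat $k=1$.

Write $t=(m+un)/(Qn)$ and $y=P(t)/\tilde P(t)$. By Fatou's lemma, it suffices to fix $\chi$ and prove that $\chi(y)\to1$ in probability when first $N\to\infty$ and then $K\to\infty$. For large $p$, write $\chi(p)=\psi(p)p^{i\tau}e^{i\theta_p}$ with $|\theta_p|\leq\pi$. Then $\sum_p\theta_p^2/p<\infty$.

With probability tending to $1$, we have $|t|\geq\sqrt K$ and $v_p(t)\leq-K/2$ for all $p\leq K$. In that case $y$ is close to $1$ as a real number, is a unit at every $p\leq K$, and is congruent to $1$ modulo the modulus of $\psi$. Hence
\[
\chi(y)=(1+o(1))\exp\Big(i\sum_{p>K}\theta_pv_p(y)\Big).
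\]
It remains to show that the last sum is small in probability.

Fix a large $K$, and fix $Q$ and $u$. Let $C$ be a common denominator for the coefficients of $P$ and $\tilde P$. Then $y=F(m,n)/\tilde F(m,n)$, where $F=C(Qn)^{\deg P}P(t)$ and the analogous $\tilde F$ are integral binary forms. For $p>K$, the substitution $(m,n)\mapsto(m+un,Qn)$ is invertible modulo $p$. So $F$ and $\tilde F$ have the same number of zeros on the projective line modulo $p$, and these zeros are simple.

For $p>K$ and $a\in\{1,2\}$ we have
\begin{equation}\label{eq:lattice}
\#\big\{(m,n)\in[N]^2:F(m,n)\neq0,\ p^a\mid F(m,n)\big\}\ll_F N^2/p^a ,
\end{equation}
and likewise for $\tilde F$. This is clear if $F$ is linear. If $F$ is irreducible, the pairs lie in at most three lattices on which $p^a\mid F$, and the nonzero vectors of such a lattice have length $\gg_Fp^{a/2}$.

For each fixed $p>K$, the pairs with $p^2\mid F$ have density $O(p^{-2})$, with an absolute constant. Using \eqref{eq:lattice} for the tail, we see that the pairs for which $p^2\mid F$ or $p^2\mid\tilde F$ for some $p>K$ have upper density $O(1/K)$. Outside this set, the sum to be estimated equals
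\[
\sum_{p>K}\theta_p\big(1_{p\mid F}-1_{p\mid\tilde F}\big).
\]
By \eqref{eq:lattice}, the primes $p>N^{1/8}$ contribute on average $\ll_{F,\tilde F}\sum_{N^{1/8}<p\ll N^2}|\theta_p|/p$. This tends to $0$ as $N\to\infty$, by the Cauchy--Schwarz inequality.

For $K<p\leq N^{1/8}$, the term $1_{p\mid F}-1_{p\mid\tilde F}$ has mean $0$ and mean square $O(1/p)$ over a period. By the Chinese remainder theorem, these primes contribute $O\big(\sum_{p>K}\theta_p^2/p\big)+O(N^{-1/2})$ in mean square, with absolute constants. Letting $N\to\infty$ and then $K\to\infty$ completes the proof.
\end{proof}

\subsection{Rational functions}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
After a M\"obius change of variable, we may assume that $R$ has order $\epsilon=\pm1$ at $0$ and that $\deg R=\pm1$. By the spectral theorem, there is a finite positive measure $\sigma$ on $\mathcal M$ with
\[
\mu(A\cap T_r^{-1}A)=\int\chi(r)\,d\sigma(\chi),\qquad\sigma(\{1\})\geq\mu(A)^2 .
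\]
Write $\sigma=\sigma_{\mathrm p}+\sigma_{\mathrm a}$ for its pretentious and aperiodic parts.

\smallskip
\emph{The pretentious part.} Fix $k$. There is $w\in L^\infty(\sigma_{\mathrm p})$ such that, for all bounded Borel functions $\varphi$,
\[
\E_{t\sim\m_k}\int\varphi(\chi)\,\chi(R(t))\,d\sigma_{\mathrm p}=\int\varphi\,w\,d\sigma_{\mathrm p} .
\]
By Lemma~\ref{lem:means}, we may replace $t$ by $rt$ on the left. For each monic irreducible factor $P$ of $R$, apply Lemma~\ref{lem:conc} to $P(t)$ and $r^{-\deg P}P(rt)$. This shows that $w(\chi)=\chi(r)^{\deg R}\,w(\chi)$ almost everywhere, for each $r\in\Q^{>0}$. Since $\deg R=\pm1$, the function $w$ vanishes away from $\chi=1$. Hence
\begin{equation}\label{eq:pret}
\E_{t\sim\m_k}\int\chi(R(t))\,d\sigma_{\mathrm p}=\sigma(\{1\}).
\end{equation}

\smallskip
\emph{The aperiodic part.} We may assume that $\sigma_{\mathrm a}\neq0$. Since $\deg R-\epsilon$ is even, $R$ has odd order at an even number of nonzero rationals. Group these in pairs. Pair each nonzero rational zero or pole of even order with a new rational number at which $R$ is finite and nonzero. Pair each irrational zero or pole with its conjugate. This gives
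\[
R(t)=c\,t^\epsilon\prod_{j=1}^{d-1}P_j(t)^{a_j}M_j(t),
\]
where $a_j\in\Z$, the $P_j$ are monic quadratics, and each $M_j$ has degree $0$ and has its zeros and poles among the roots of $P_j$. Choose one more monic quadratic $P_d$ so that $tP_1\cdots P_d$ has no repeated root.

Equip $\mathcal M\times S^1\times S^1$ with the product of the normalization of $\sigma_{\mathrm a}$ and Haar measure, and with the action
\[
T_{(r,r')}(\chi,z,z')=\big(\chi,\ \chi(r)z,\ \chi(r')z'\big).
\]
We apply Theorem~\ref{thm:general} with $q=2$, $D=(2,0)$, $e=(0,\epsilon)$ and
\begin{align*}
W_0&=(1,t^\epsilon),& f_0&=\chi(c)\,z^{-(a_1+\dots+a_{d-1})}z',\\
W_j&=(P_j,M_j),& f_j&=z^{a_j}z'\qquad(1\leq j<d),\\
W_d&=(P_d,1),& f_d&=(z')^{-d}.
\end{align*}
Then $\prod_jT_{W_j(t)}f_j=\chi(R(t))$. Moreover $T_{n^e}f_0=\chi(n)^\epsilon f_0$, so $f_0$ is uniform by the theorem of Frantzikinakis and Host and dominated convergence. Therefore
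\[
\lim_{k\to\infty}\E_{t\sim\m_k}\int\chi(R(t))\,d\sigma_{\mathrm a}=0 .
\]

Combining this with \eqref{eq:pret}, we get
\[
\lim_{k\to\infty}\E_{t\sim\m_k}\mu\big(A\cap T_{R(t)}^{-1}A\big)=\sigma(\{1\})\geq\mu(A)^2 .
\]
Since the means are diffuse, the theorem follows.
\end{proof}

\subsection{Euler bricks}

\begin{proof}[Proof of Corollary~\ref{cor:brick}]
We use Saunderson's classical family. For $t\in\Q\setminus\{0,\pm1\}$, let $u=t^2-1$, $v=2t$ and $w=t^2+1$, so that $u^2+v^2=w^2$. The rationals
\[
x_0=|u(4v^2-w^2)|,\qquad y_0=|v(4u^2-w^2)|,\qquad z_0=|4uvw|
\]
are positive, and
\[
x_0^2+y_0^2=w^6,\qquad x_0^2+z_0^2=u^2(4v^2+w^2)^2,\qquad y_0^2+z_0^2=v^2(4u^2+w^2)^2 .
\]
We have $z_0/x_0=|R(t)|$, where
\[
R(t)=\frac{8t(t^2+1)}{(t^2-4t+1)(t^2+4t+1)} .
\]
This function has simple zeros at $0$ and $\infty$, so Theorem~\ref{thm:rec} applies.

Let $E\subset\N$ have positive upper density along a multiplicative F\o lner sequence. By Theorem~\ref{thm:rec} and the correspondence principle \cite[Section 2]{DLMS}, there is $t\notin\{0,\pm1\}$ for which $\{x\in E:x|R(t)|\in E\}$ has positive upper density. The multiples of any fixed integer have multiplicative density $1$. So this set contains an $x$ for which $xy_0/x_0$ is an integer. Then $(x,\ xy_0/x_0,\ xz_0/x_0)$ is an Euler brick whose first and third edges lie in $E$.
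\end{proof}

\section{Open questions}\label{sec:open}

Two further ingredients would be needed to deduce Conjecture~\ref{conj} from Theorem~\ref{thm:main}. One is a lower bound for \eqref{eq:triple} when $f_0$ is structured. The other is the case $f_0=1$, a problem about two quadratic forms that are usually both irreducible. Such problems are the subject of \cite[Conjecture 2]{FKM2}, which our argument does not address.

Theorem~\ref{thm:entropy} applies equally well when no form is reducible, as happens for $x^2+y^2=2z^2$. Reducibility enters only in \eqref{eq:zero}, where zero entropy is compared with uniformity.

\begin{question}
Is there an analogue of Theorem~\ref{thm:main} in which all the forms are irreducible, with Gowers norms taken over the corresponding quadratic field?
\end{question}

The means $\m_k$ are sufficient for applications to recurrence, but it would be good to know whether the iteration is necessary.

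\begin{question}
Does the conclusion of Theorem~\ref{thm:main} hold for ordinary averages over $t=m/n$ with $m,n\in[N]$, in the sense that they tend to $0$ as $N\to\infty$?
\end{question}

Finally, Lemma~\ref{lem:orbit} has no counterpart for forms with three or more distinct roots.

\begin{question}
Does Theorem~\ref{thm:general} extend to pairwise coprime squarefree binary forms of a common degree at least $3$ that split into linear factors?
\end{question}

\end{document}
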